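\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}\newcommand{\bL}{\mathbb L}
\newcommand{\rS}{\mathrm S}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\Fin}{\mathrm{Fin}}\newcommand{\con}{\mathrm{con}}
\DeclareMathOperator{\Emb}{Emb}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\colim}{colim}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}

\title{Homotopy invariance of spaces of knots at odd primes}
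\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Let $N_1$ and $N_2$ be homotopy equivalent, closed, simply-connected smooth manifolds of dimension $n\geqslant5$. We prove that their spaces of long knots are homotopy equivalent after completion at any odd prime $p$. We prove the same for the spaces $\Emb(\rS^1,N_i)$ of knotted circles if $n\geqslant8$ is even and $p\geqslant5$. For all $n\geqslant7$, the homotopy groups of $\Emb(\rS^1,N)$ depend only on the homotopy type of $N$ once $6$ is inverted. The proof uses controlled surgery to map both manifolds onto one compact space with mod~$p$ acyclic fibers, and it recovers their $p$--completed configuration categories from that space.
\end{abstract}

How much of a manifold $N$ can be seen in the algebraic topology of its space of knots? Motivated by a question of Viro, Arone and Szymik~\cite{AS} proved that the homotopy $(2n-7)$--type of $\Emb(\rS^1,N)$ is a homeomorphism invariant of the closed $n$--manifold $N$. Knudsen and Kupers~\cite{KK} removed the bound on the degree for simply-connected $4$--manifolds. We show that in higher dimensions, at odd primes, one can remove the bound and also replace the homeomorphism by a homotopy equivalence.

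Let $\rS(N)$ be the tangent sphere bundle, and let $\Emb_*(\rS^1,N)$ be the fiber of the map $\Emb(\rS^1,N)\to\rS(N)$ that records the direction of a knot at the basepoint. This is the space of \emph{long knots}. It is equivalent to the space of arcs with prescribed ends in the complement of an open disc in $N$.

\begin{letterthm}\label{A}
Let $N_1$ and $N_2$ be homotopy equivalent, closed, simply-connected smooth manifolds of dimension $n\geqslant5$. For every odd prime $p$ there is a homotopy equivalence
\[
\Emb_*(\rS^1,N_1)^\wedge_p\simeq\Emb_*(\rS^1,N_2)^\wedge_p .
\]
\end{letterthm}

\begin{letterthm}\label{B}
Suppose in addition that $n\geqslant7$ and $p\geqslant5$. If $n$ is even, or if $H_3(N_1;\Z_p)=0$, then
\[
\Emb(\rS^1,N_1)^\wedge_p\simeq\Emb(\rS^1,N_2)^\wedge_p .
\]
\end{letterthm}

In all odd dimensions we obtain an equivalence between the loop spaces of the two sides (Proposition~\ref{loops}). Thus, for $n\geqslant7$, all homotopy groups of $\Emb(\rS^1,N)$ are homotopy invariants of $N$ after inverting $6$ (Corollary~\ref{groups}). The theorems apply to infinite families of pairwise non-homeomorphic manifolds, such as homotopy complex projective spaces. We prove nothing at the prime $2$.

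We use embedding calculus in the form given to it by Boavida de Brito and Weiss~\cite{BW}. Their \emph{configuration category} $\con(N)$ records the configuration spaces of $N$, together with all ways in which points can collide or be forgotten. It has a functor to the category $\Fin$ of finite sets.

\begin{letterthm}\label{C}
Under the hypotheses of Theorem~\ref{A}, the $p$--completions of $\con(N_1)$ and $\con(N_2)$ are equivalent over $\Fin$.
\end{letterthm}

A homotopy equivalence does not induce maps between configuration spaces. The next result provides a substitute.

\begin{letterthm}\label{D}
Under the hypotheses of Theorem~\ref{A}, there are a compact metrizable space $X$ and surjections $N_1\to X\leftarrow N_2$ all of whose fibers have the mod~$p$ \v Cech cohomology of a point.
\end{letterthm}

The method behind Theorem~\ref{D} is due to Dranishnikov, Ferry, and Weinberger~\cite{DFW}. They used the vanishing of the mod~$p$ $K$--theory of Eilenberg--Mac\,Lane spaces to find non-homeomorphic manifolds with a common cell-like image. Cell-like maps realize only odd torsion in the structure set. We observe that mod~$p$ acyclic maps realize all of it, and that they suffice for embedding calculus.

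The closest predecessors of Theorem~\ref{C} concern configuration spaces. These are not homotopy invariants of closed manifolds in general~\cite{LS}. In the simply-connected case their real homotopy types are~\cite{CW,Id1}. Idrissi~\cite{Id2} has proved integral invariance for at most $c$ points in a $c$--connected manifold, and for any number of points in a range of degrees. His introduction surveys further work, including a theorem of Raptis on cell-like maps between manifolds, of which our Lemma~\ref{conf}(a) is a relative.

Theorem~\ref{C} does not formally imply the results on knots. The model in~\cite{BW} also involves the straight lines in the tangent spaces, and an equivalence of configuration categories need not respect these. For long knots, we show that the discrepancy does not matter. For circles, we reduce it to one cohomology class, and we show that this class vanishes in even dimensions.

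Section~\ref{s1} contains the proof of Theorem~\ref{D}, and Section~\ref{s2} that of Theorem~\ref{C}. In Section~\ref{s3} we describe the completed space of knots as a pullback. Theorems~\ref{A} and~\ref{B} are proved in Sections~\ref{s4} and~\ref{s5}. Section~\ref{s6} gives applications and lists the cases that remain.

\begin{notation}
Throughout, $p$ is an odd prime, $\Z_p$ is the ring of $p$--adic integers, and $N$ is a closed simply-connected smooth manifold of dimension $n\geqslant5$. Unspecified coefficients are $\F_p$, and the cohomology of a metrizable space is \v Cech cohomology. We complete only spaces whose components are nilpotent of finite type. For these, $p$--completion is localization at mod~$p$ homology~\cite{BK}. A space is \emph{$p$--complete} if it is local in this sense. Such spaces are closed under homotopy limits.
\end{notation}

\section{Acyclic quotients}\label{s1}

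A \emph{compactum} is a compact metrizable space. We write $\dim_pY\leqslant2$ if every map from a closed subset of $Y$ to $K(\F_p,2)$ extends over $Y$. A surjection of compacta is \emph{acyclic} if its fibers have the cohomology of a point. It is $UV^1$ if its fibers are connected and simply-connected in the sense of shape theory. Both conditions depend only on the homeomorphism types of the fibers. We use Dranishnikov's resolution theorem~\cite{Dr}, in the form stated in~\cite{Le}.

\begin{theorem}\label{resolution}
Every compactum $Y$ with $\dim_pY\leqslant2$ is the image of a compactum of covering dimension at most $2$ under an acyclic $UV^1$ map.
\end{theorem}

Let $\bL$ be the periodic quadratic $L$--theory spectrum of $\Z$, and let $H_*(-;\bL)$ be the associated Steenrod homology of compacta. The space $K(\F_p,2)$ has trivial reduced $\bL$--homology. Indeed, its reduced integral homology is $p$--primary torsion, we have $\bL[1/2]\simeq KO[1/2]$, and its reduced $K$--theory vanishes~\cite{AH}. It is essential here that $p$ is odd.

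\begin{lemma}\label{kill}
Suppose that $x\in H_n(N;\bL)$ maps to zero in $H_n(\mathrm{pt};\bL)$. Then there is a compactum $Y\supset N$ with $\dim_p(Y/N)\leqslant2$ such that $x$ maps to zero in $H_n(Y;\bL)$.
\end{lemma}

\begin{proof}
We follow Dranishnikov's construction; compare~\cite{DFW}. We build a tower of finite polyhedra $Y_i\supset N$, whose maps are homeomorphisms over $N$, with compatible classes $y_i\in H_{n+1}(Y_i,N;\bL)$ whose boundary is $x$. For $Y_0$ we take the cone on $N$.

Let $K$ be a simplicial complex of type $K(\F_p,2)$. An \emph{extension problem} on $Y_i$ is a map $g\colon A\to K$ from a subpolyhedron disjoint from $N$. Given one, extend $g$, after a homotopy, to a PL map on a regular neighborhood $B$ of $A\cup N$. Let $C$ be the closure of $Y_i\setminus B$, and put
\[
Y'=\mathrm{graph}(g)\cup(C\times K)\subset Y_i\times K .
\]
The map $Y'\to Y_i$ is a homeomorphism over $N$. It is an $\bL$--homology isomorphism because $C\times K\to C$ is one. Hence $y_i$ lifts to $Y'$. The lift is carried by the polyhedron $Y_{i+1}$ obtained by replacing $K$ with a large finite subcomplex. On $Y_{i+1}$, the projection to $K$ solves the pulled back extension problem.

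Up to homotopy, each $Y_i$ has only countably many extension problems in which $A$ is a subcomplex of an iterated barycentric subdivision. Arrange that the pullback of each of them is treated at some stage, and let $Y=\lim Y_i$. By continuity of cohomology, any map to $K$ from a compact subset of $Y\setminus N$ is homotopic to a map pulled back from one of these problems. It therefore extends over $Y$. The countable sum theorem for cohomological dimension gives $\dim_p(Y/N)\leqslant2$. By the Milnor sequence, the $y_i$ come from a class in $H_{n+1}(Y,N;\bL)$, and its boundary is $x$.
\end{proof}

\begin{proposition}\label{quotient}
For $x$ as in Lemma~\ref{kill}, there is an acyclic $UV^1$ map $\varphi\colon N\to X$ onto a compactum with $\varphi_*x=0$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{resolution} to $Y/N$, pull the resolution back to $Y$, and collapse the fiber over each point of $N$ to that point. We obtain an acyclic $UV^1$ map $Z\to Y$ of compacta that is a homeomorphism over $N$, with $\dim(Z\setminus N)\leqslant2$.

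Since $N$ is a simply-connected ANR, the Kuratowski--Dugundji extension theorem gives a retraction $Z\to N$. The retractions form a complete metric space. As $n\geqslant5$, those that are injective on a given compact subset of $Z\setminus N$ form a dense $G_\delta$, by general position. Baire's theorem gives a retraction $r$ that is injective on $Z\setminus N$.

The closed set $(r\times r)(Z\times_YZ)$ is then an equivalence relation on $N$. Each of its classes is a point or a homeomorphic image of a fiber of $Z\to Y$. The quotient map $\varphi\colon N\to X$ is thus an acyclic $UV^1$ map onto a compactum. The map $\varphi r$ descends to $Y$, where it extends $\varphi$. Hence $\varphi_*x=0$.
\end{proof}

We need two results from controlled topology, which we combine as in~\cite{DFW}.

The first is the existence part of continuously controlled surgery~\cite{Pe}. Let $\varphi\colon N\to X$ be a $UV^1$ map onto a compactum, and use its mapping cylinder to regard $X$ as the boundary at infinity of $N\times[0,1)$. Suppose that a normal invariant lies in the kernel of
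\[
[N,G/\mathrm{Top}]\longrightarrow H_n(N;\bL)\longrightarrow H_n(X;\bL).
\]
Then it is the normal invariant of a proper homotopy equivalence $g\colon M\to N\times[0,1)$ of topological manifolds with boundary that is \emph{controlled} over $X$. This means that the tracks of the homotopies, measured in $X$, have diameters tending to zero at infinity.

The second is Quinn's end theorem~\cite[Thm.~1.4]{Qu}. Let $e\colon M\to X$ be a map from a manifold of dimension at least $6$, with compact boundary, to a locally $1$--connected compactum. If the end of $e$ is onto, tame, $0$--LC and $1$--LC, then one can add boundary to $M$ to obtain a compact manifold over which $e$ extends.

\begin{proof}[Proof of Theorem~\ref{D}]
Put $N=N_1$. The normal invariant of a homotopy equivalence $N_2\to N$ defines a class $x\in H_n(N;\bL)$. Its image in $H_n(\mathrm{pt};\bL)$ is the surgery obstruction, which is zero. Choose $\varphi$ by Proposition~\ref{quotient}, and choose $g\colon M\to N\times[0,1)$ as above. Let $e\colon M\to X$ be the composite of $g$, the projection, and $\varphi$.

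The space $X$ is locally $1$--connected, being a $UV^1$ image of a manifold. The conditions on the end hold for $N\times[0,1)$ because $\varphi$ is $UV^1$, and they are invariant under controlled equivalences. We obtain a new boundary component $N'$ of $M$ and a map $\varphi'\colon N'\to X$.

Fix $\xi\in X$. Consider the inverse system of the sets $e^{-1}(U)\setminus C$, where $U$ is a neighborhood of $\xi$ and $C\subset M$ is compact. A collar of $N'$ shows that the colimit of their cohomology groups is $H^*(\varphi'^{-1}\xi)$. By control, $g$ is a pro-homotopy equivalence to the corresponding system for $N\times[0,1)$, which computes $H^*(\varphi^{-1}\xi)$. Thus $\varphi'$ is surjective and acyclic.

Pushing $N'$ into its collar and applying $g$ gives a homotopy equivalence $N'\to N$ with the same normal invariant as $N_2\to N$. A topological structure on a closed simply-connected manifold of dimension at least $5$ is determined by its normal invariant. Hence $N'$ is homeomorphic to $N_2$.
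\end{proof}

\section{Configuration categories}\label{s2}

From now on, categories are $\infty$--categories, and limits, pullbacks, and fibers are homotopy invariant ones.

Let $C_J(M)$ be the space of injections of a finite set $J$ into a space $M$. For an $m$--manifold $M$, the category $\con(M)$ of~\cite{BW} can be described as the category of finite disjoint unions of copies of $\R^m$ and embeddings, taken over $M$. It is functorial in embeddings of any codimension. Taking components gives a conservative functor to $\Fin$, with fiber $C_J(M)$ over $J$. If $D\subset M$ is the image of an object $c$ over $J$, then
\begin{equation}\label{slice}
\con(M)_{/c}\simeq\con(D)\simeq\textstyle\prod_J\con(\R^m).
\end{equation}

\begin{notation}
For a category $\cC$ over $\Fin$ and a chain $\sigma=(J_0\to\dots\to J_r)$ in $\Fin$, we write $\cC_\sigma$ for the space of lifts of $\sigma$ to $\cC$.
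\end{notation}

The diagram $\sigma\mapsto\cC_\sigma$ determines $\cC$. The space $\con(N)_\sigma$ fibers over $C_{J_r}(N)$, and the fiber is a product of configuration spaces of $\R^n$. In particular it is simply-connected and of finite type. The \emph{$p$--completion} $\con(N)^\wedge_p$ is obtained by completing each of these spaces. It is again a category, since completion preserves the pullbacks in the Segal condition. Likewise, its slices are the completions of the products~\eqref{slice}.

For objects $d$ and $c$ over $I$ and $J$, the space $\Map(d,c)$ is the fiber of $C_I(D)\to C_I(N)$. Its components are nilpotent of finite type, and they correspond to the maps $I\to J$. So the homotopy category of $\con(N)$ is $\Fin$.

Fix an acyclic map $\varphi\colon N\to X$. We shall reconstruct $\con(N)^\wedge_p$ from $X$. For an open set $U\subset X$, put $\tilde U=\varphi^{-1}U$. Let $Z_j(U)\subset C_j(\tilde U)$ be the open set of configurations whose points have distinct images in $X$.

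\begin{lemma}\label{conf}
\textup{(a)} The maps $C_j(\tilde U)\leftarrow Z_j(U)\to C_j(U)$ induce isomorphisms in cohomology.

\textup{(b)} Let $z\in Z_j(X)$. Let $U$ run through the neighborhoods of the finite set $\varphi(z)$, and let $D$ run through the unions of small disjoint discs around the points of $z$. Then, for all $i$, restriction is an isomorphism
\[
\colim_UH^*(C_i(\tilde U))\longrightarrow\colim_DH^*(C_i(D)).
\]
\end{lemma}

\begin{proof}
(a) The second map is proper with acyclic fibers, so the Vietoris--Begle theorem applies. The first is an open inclusion of oriented manifolds. By Poincar\'e duality it suffices to treat compactly supported cohomology $H_c^*$, and so to compare the two closed complements in $\tilde U^j$. These are $\Delta(\tilde U)\subset(\varphi^j)^{-1}\Delta(U)$, where $\Delta$ denotes the fat diagonal. Both map properly to $\Delta(U)$, inducing isomorphisms on $H_c^*$. For the larger set this is Vietoris--Begle. For the smaller one, apply Vietoris--Begle to the maps $\tilde U^k\to U^k$, and use Mayer--Vietoris for the closed cover by diagonals.

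(b) The fibers of $\varphi$ are acyclic, and the inclusion of a relatively compact open subset of a manifold has finite rank on homology. Hence $\{D\}\to\{\tilde U\}$ is a pro-isomorphism on homology, and by duality on $H_c^*$. The K\"unneth theorem and Mayer--Vietoris give pro-isomorphisms on $H_c^*$ for the $i$--th powers and their fat diagonals, and therefore for the configuration spaces. Now apply duality again.
\end{proof}

A space is \emph{$p$--finite} if it has finitely many components and finitely many non-trivial homotopy groups, all of them finite $p$--groups. Such spaces are closed under finite limits and mapping spaces. Each component is a finite tower of principal fibrations with fibers $K(\F_p,m)$. Therefore a cohomology isomorphism of metrizable spaces induces an equivalence on spaces of maps into any $p$--finite CW complex. It also does so on the spaces $\Map_B(-,E)$ of lifts along any map $E\to B$ of $p$--finite spaces. The same holds for filtered colimits as in Lemma~\ref{conf}(b).

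The space $C_j(N)$ is simply-connected. Any local system $G$ of $p$--finite spaces on it is thus pulled back from such a map $E\to B$: take for $B$ the universal cover of the classifying space of the self-equivalences of the fiber.

Let $\iota_j\colon C_j(N)\to\con(N)$ be the inclusion of a fiber, and let $\iota_{j*}$ be the right adjoint to restriction $\iota_j^*$ of presheaves of spaces. Define $\cK(N)$ to be the closure under finite limits of the presheaves $\iota_{j*}G$, for all $j\geqslant0$ and all $p$--finite local systems $G$. We call these presheaves the \emph{generators}.

For an open set $O\subset N$, the functor $\con(O)\to\con(N)$ is a right fibration. Let $h_O$ be the corresponding presheaf. If $O$ is the image of an object $c$, then $h_O$ is the representable presheaf $h_c$. By adjunction,
\begin{equation}\label{sections}
\Map(h_O,\iota_{j*}G)\simeq\Gamma(C_j(O);G).
\end{equation}
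In particular, every object of $\cK(N)$ is truncated and has $p$--finite values. We define a limit-preserving functor $\Phi$ to presheaves on $X$ by $(\Phi F)(U)=\Map(h_{\tilde U},F)$.

\begin{proposition}\label{intrinsic}
The functor $\Phi$ is fully faithful on $\cK(N)$, and the essential image of $\cK(N)$ depends only on $X$. For $F\in\cK(N)$ and $z\in Z_j(X)$, restriction is an equivalence
\begin{equation}\label{stalk}
\colim_{U\supset\varphi(z)}(\Phi F)(U)\longrightarrow F(z).
\end{equation}
\end{proposition}

\begin{proof}
For generators, \eqref{stalk} is an equivalence by~\eqref{sections} and Lemma~\ref{conf}(b). Both sides preserve finite limits, so it is an equivalence for all $F\in\cK(N)$.

Put $Z=Z_j(X)$. A sheaf of spaces $A$ on $Z$ gives a presheaf $t_*A\colon U\mapsto A(Z_j(U))$ on $X$. The functor $t_*$ has a left exact left adjoint $t^*$, and the stalk of $t^*\Phi F$ at $z$ is the left side of~\eqref{stalk}. Regard local systems as locally constant sheaves. Lemma~\ref{conf}(a) gives $\Phi\iota_{j*}G\simeq t_*(G|_Z)$. The unit $F\to\iota_{j*}\iota_j^*F$ thus induces a map $t^*\Phi F\to(\iota_j^*F)|_Z$, which on stalks is~\eqref{stalk}. Both sheaves are truncated, so this map is an equivalence. Consequently,
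\[
\Map(\Phi F,\Phi\iota_{j*}G)\simeq\Map\bigl((\iota_j^*F)|_Z,G|_Z\bigr)\simeq\Map(\iota_j^*F,G)\simeq\Map(F,\iota_{j*}G).
\]
The middle step applies Lemma~\ref{conf}(a) to the $p$--finite local system $z\mapsto\Map(F(z),G(z))$. Passing to finite limits in the target proves full faithfulness.

It follows that the image is the closure of the presheaves $\Phi\iota_{j*}G$ under finite limits. By Lemma~\ref{conf}(a), we have $[C_j(N),B]\cong[Z,B]\cong[C_j(X),B]$ for every $p$--finite $B$. The same lemma then shows that the presheaves $\Phi\iota_{j*}G$ are precisely those of the form
\[
U\longmapsto\Map_B(C_j(U),E),
\]
for maps $C_j(X)\to B\leftarrow E$ with $B$ and $E$ both $p$--finite. This description involves only $X$.
\end{proof}

Let $\cE(N)$ be the opposite of the full category of those functors from $\cK(N)$ to spaces that are equivalent to an evaluation $\mathrm{ev}_c\colon F\mapsto F(c)$.

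\begin{proposition}\label{recover}
The functor $c\mapsto\mathrm{ev}_c$ induces an equivalence $\con(N)^\wedge_p\simeq\cE(N)$.
\end{proposition}

\begin{proof}
For a space $Y$ of finite type, let $Y_s$ be obtained by applying to each component the $s$--th stage of the mod~$p$ Bousfield--Kan tower, and then the $s$--th Postnikov section. This is a functorial tower of $p$--finite spaces under $Y$. It satisfies $\lim Y_s\simeq Y^\wedge_p$ and $\colim H^*(Y_s)\cong H^*(Y)$, by~\cite[III.6]{BK}. Hence $\colim\Map(Y_s,K)\simeq\Map(Y,K)$ for every $p$--finite $K$.

Apply this objectwise to $h_c$. With the monad $R_s=\prod_{j\leqslant s}\iota_{j*}\iota_j^*$, define a tower of presheaves under $h_c$ by
\[
A_s=\Tot R_s^{\bullet+1}(h_c)_s .
\]
Each term of the cosimplicial object is an $s$--truncated finite product of generators. So $\Tot$ agrees with the finite limit $\Tot_{s+1}$, and $A_s\in\cK(N)$. For $j\leqslant s$ the resolution splits after applying $\iota_j^*$, so that $\iota_j^*A_s\simeq\iota_j^*(h_c)_s$.

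Since $C_j(N)$ is homotopy finite, it follows that the map $\colim_s\Map(A_s,F)\to F(c)$ is an equivalence for generators $F$. It is then an equivalence for all $F\in\cK(N)$. By the Yoneda lemma, the space of transformations $\mathrm{ev}_c\to\mathrm{ev}_d$ is
\[
\textstyle\lim_sA_s(d)\simeq\Map(d,c)^\wedge_p .
\]
Thus $\con(N)\to\cE(N)$ is essentially surjective and completes the mapping spaces. In particular, $\cE(N)$ has homotopy category $\Fin$. Its fiber over $J$ is connected with loop space $(\Omega C_J(N))^\wedge_p$, and so it is $C_J(N)^\wedge_p$. The space $\cE(N)_\sigma$ fibers over a product of these fibers, with fiber a product of components of mapping spaces. It is therefore the completion of $\con(N)_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Choose $X$ by Theorem~\ref{D}. Proposition~\ref{intrinsic} gives $\cK(N_1)\simeq\cK(N_2)$. Every object of $\con(N_i)$ is equivalent to a point of some $Z_j(X)$, and every configuration in $X$ lifts to such a point. By~\eqref{stalk}, the evaluations on the two sides correspond. Hence $\cE(N_1)\simeq\cE(N_2)$. This equivalence lies over $\Fin$, because $\Fin$ is the homotopy category of both sides and each of its self-equivalences is isomorphic to the identity.
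\end{proof}

\section{A model for the completed space of knots}\label{s3}

We need a completed version of the pullback square of~\cite{BW}. Let $\cC$ be $\con(N)$ or its completion. For an open set $O\subset\rS^1$ that is a disjoint union of finitely many intervals, put
\[
F(O)=\Map_{\Fin}(\con(O),\cC),\qquad V=\Map_{\Fin}(\con(\R),\cC).
\]
The orientation-preserving parametrizations of an interval form a contractible space. Restriction to intervals therefore gives a natural map $F(O)\to\Map(O,V)$. For any map $\lambda\colon A\to V$ we set
\[
P_\lambda(O)=F(O)\times_{\Map(O,V)}\Map(O,A).
\]

\begin{lemma}\label{intervals}
Let $J=\pi_0O$. Evaluation at terminal objects gives an equivalence $P_\lambda(O)\simeq\cC_J\times_{(\cC_1)^J}A^J$.
\end{lemma}

\begin{proof}
Let $c\in\cC_J$ have components $c_j$. The fiber of $F(O)\to\cC_J$ over $c$ is the space of functors
\[
\textstyle\prod_j\con(O_j)\longrightarrow\cC_{/c}\simeq\prod_j\cC_{/c_j}
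\]
over $\Fin^J$. The $j$--th component amounts to a functor from $\con(O\setminus O_j)$ to the category of functors $\con(O_j)\to\cC_{/c_j}$ over $\Fin$. That category is a groupoid, since $\cC\to\Fin$ is conservative. So the component is determined by its value at the initial object of $\con(O\setminus O_j)$. This identifies our fiber with the fiber of $V^J\to(\cC_1)^J$. Hence $F(O)\simeq\cC_J\times_{(\cC_1)^J}V^J$, and the lemma follows.
\end{proof}

For $\cC=\con(N)$, functoriality gives a map $\rS(N)\simeq\Emb(\R,N)\to V$. The lemma identifies the resulting presheaf with $\Emb(-,N)$.

\begin{notation}
From now on $\cC=\con(N)^\wedge_p$, and $F$ and $V$ refer to this category. We put $S=\cC_{2\to1}$ and $F(\rS^1)=\lim_OF(O)$, and we write $\Lambda$ for the free loop space.
\end{notation}

Evaluation on two consecutive subintervals of $\R$ gives a map $V\to S$. The composite $\rS(N)\to V\to S$ is a $p$--completion. The space $V$ is $p$--complete, as a limit of the spaces $\cC_\sigma$. Therefore $\rS(N)\to V$ extends uniquely to a section
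\[
\lambda\colon S\longrightarrow V,
\]
which we call the \emph{linear section}. It is the only ingredient of our model that is not defined in terms of $\cC$.

\begin{proposition}\label{model}
The space $\Emb(\rS^1,N)$ is connected and nilpotent of finite type, and
\[
\Emb(\rS^1,N)^\wedge_p\simeq F(\rS^1)\times_{\Lambda V}\Lambda S,
\]
where the pullback is formed along $\Lambda\lambda$. The equivalence respects evaluation at the basepoint of $\rS^1$.
\end{proposition}

\begin{proof}
The right side is $\lim_OP_\lambda(O)$. The corresponding limit for $\Emb(-,N)$ is $\Emb(\rS^1,N)$, because embedding calculus converges in codimension at least $3$~\cite{GK,GW}. By Lemma~\ref{intervals}, the map $\Emb(O,N)\to P_\lambda(O)$ is a $p$--completion for every $O$.

We compare the two Taylor towers~\cite{We}. On first stages we have the completion $\Lambda\rS(N)\to\Lambda S$. For $k\geqslant2$, the $k$--th layers are spaces of sections over a finite CW pair of dimension $k$. The fibers of the two fibrations are the total fiber of the $k$--cube $J\mapsto C_J(N)$ and its completion. These are $(k-1)(n-2)$--connected. So the layers are $((k-1)(n-3)-1)$--connected, and the map between them tensors finitely generated homotopy groups with $\Z_p$. By the five lemma, the map on each stage does the same. The stages are connected finite limits of simply-connected spaces, hence nilpotent. The connectivity of the layers tends to infinity, and the result follows.
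\end{proof}

Let $E_n$ be the little $n$--discs operad, and let $Q$ be its aritywise $p$--completion. For operads whose spaces of nullary and unary operations are contractible, derived maps of operads agree with maps over $\Fin$ of the associated categories~\cite[Thm.~7.5]{BW}. The category associated with $E_n$ is $\con(\R^n)$. Hence, on fibers over $\cC_1$, the map $V\to S$ is the evaluation $\Map(E_1,Q)\to Q(2)$.

\begin{lemma}\label{W}
The fiber $W$ of $V\to S$ is $(2n-5)$--connected. If $n\geqslant7$ and $p\geqslant5$, its only non-zero homotopy group in degrees at most $2n-1$ is $\pi_{2n-4}W\cong\Z_p$.
\end{lemma}

\begin{proof}
Filter $\Map(E_1,Q)$ by arity~\cite{GoW}. The second stage is $Q(2)$. The associahedron in arity $j$ is a $(j-2)$--disc, so the layer in arity $j\geqslant3$ is $\Omega^{j-2}Y_j$. Here $Y_j$ is the total fiber of the $j$--cube $J\mapsto Q(J)$, which is $(j-1)(n-2)$--connected. The layer is thus $((j-1)(n-3)+1)$--connected. This proves the first claim, and it shows that $W\to\Omega Y_3$ has a $(3n-8)$--connected fiber.

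The space $Y_3$ is the completed fiber of $\rS^{n-1}\vee\rS^{n-1}\to\rS^{n-1}\times\rS^{n-1}$. That fiber is a wedge of $\rS^{2n-3}$ and spheres of dimension at least $3n-5$. For $n\geqslant7$ and $i\leqslant2n-1$ we get $\pi_iW\cong\pi_{i+1}(\rS^{2n-3})\otimes\Z_p$. The stable stems in degrees $1$, $2$, and $3$ vanish at primes $p\geqslant5$.
\end{proof}

\section{Long knots}\label{s4}

In this section and the next, we use Theorem~\ref{C} to identify the completed configuration categories of $N_1$ and $N_2$ with one category $\cC$. The map $V\to S$ then has two linear sections $\lambda_1$ and $\lambda_2$. Since $W$ is connected, we may assume that they agree at a basepoint of $S$.

\begin{lemma}\label{vector}
Let $M$ be $N_1$ or $N_1\setminus\mathrm{pt}$, and suppose that $M$ has a nowhere zero vector field. Let $V'\to S'$ be the pullback of $V\to S$ along $M^\wedge_p\to\cC_1$. Then $\Omega\lambda_1$ and $\Omega\lambda_2$ are homotopic as maps $\Omega S'\to\Omega V'$.
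\end{lemma}

\begin{proof}
The fibration $S'\to M^\wedge_p$ is the completed sphere bundle of $M$, so it has a section. Loop multiplication gives an equivalence
\[
\Omega(\rS^{n-1})^\wedge_p\times\Omega M^\wedge_p\longrightarrow\Omega S'.
\]
The spaces $\rS^{n-1}$ and $M$ have dimension at most $n\leqslant2n-5$. By Lemma~\ref{W}, the two sections are based homotopic on each of them. As $V'$ is $p$--complete, the homotopies extend over the completions. Since the maps $\Omega\lambda_i$ preserve loop multiplication, they are homotopic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $F_*$ be the fiber of the evaluation $F(\rS^1)\to V$ at the basepoint $*\in\rS^1$. The space $\rS(N_i)$ is simply-connected, so completion preserves the fiber sequence that defines long knots. Proposition~\ref{model} gives
\[
\Emb_*(\rS^1,N_i)^\wedge_p\simeq F_*\times_{\Omega V}\Omega S,
\]
with the pullback formed along $\Omega\lambda_i$.

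Take $M=N_1\setminus\mathrm{pt}$. The fiber of the first projection $\cC_2\to\cC_1$ is $M^\wedge_p$, and the second projection restricts to the completed inclusion $M^\wedge_p\to\cC_1$. We claim that $F_*\to\Omega V\to\Omega\cC_1$ lifts to $\Omega M^\wedge_p$.

To see this, cover $\rS^1$ by intervals $I$ and $K$ whose intersection consists of two intervals $I_\pm$, and so that $*$ lies in an interval $I_0\subset I\setminus K$. Evaluate an element of $F_*$ on
\[
I_0\sqcup I_+\ \subset\ I_0\sqcup K\ \supset\ I_0\sqcup I_- .
\]
The result is a path in $M^\wedge_p$. Its endpoints are fixed, because they are determined by the value on $I$. It lifts the part of the loop in $\cC_1$ that runs through $K$, and the remaining part of that loop is fixed as well. Since $M^\wedge_p$ and $\Omega\cC_1$ are connected, the claim follows.

We obtain a lift $F_*\to\Omega V'$ that does not depend on $i$. Therefore
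\[
\Emb_*(\rS^1,N_i)^\wedge_p\simeq F_*\times_{\Omega V'}\Omega S'.
\]
The open manifold $M$ has a nowhere zero vector field. By Lemma~\ref{vector}, the two pullbacks are equivalent.
\end{proof}

\section{Knotted circles}\label{s5}

\begin{proposition}\label{loops}
Under the hypotheses of Theorem~\ref{A}, suppose that $\chi(N_1)=0$, as is the case for odd $n$. Then the spaces $\Omega\Emb(\rS^1,N_i)^\wedge_p$, for $i=1,2$, are homotopy equivalent.
\end{proposition}

\begin{proof}
The space $V$ is simply-connected, so $\Lambda V$ is connected. Choose a point of $F(\rS^1)$ and a path from its image to the constant loop. This gives basepoints in both pullbacks of Proposition~\ref{model}. Their loop spaces are the pullbacks of a single map $\Omega F(\rS^1)\to\Lambda\Omega V$ along the maps $\Lambda\Omega\lambda_i$. These are homotopic by Lemma~\ref{vector} with $M=N_1$.
\end{proof}

To prove Theorem~\ref{B} we compare the sections themselves. Let $G$ be the identity component of the derived automorphisms of $Q$, and let a subscript $G$ denote homotopy orbits. The slices $\cC_{/c}$ form a family over the simply-connected space $\cC_1$, classified by a map to $BG$. Thus $V\to S$ is pulled back from the universal fibration
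\begin{equation}\label{universal}
W\longrightarrow\Map(E_1,Q)_G\longrightarrow Q(2)_G .
\end{equation}
The next lemma is an analogue of Drinfeld's observation that the hexagon relation determines the quadratic term of an associator.

\begin{lemma}\label{class}
Let $n$ be even and $p\geqslant5$. There is a class $w\in H^{2n-4}(\Map(E_1,Q)_G;\Z_p)$ whose restriction to $W$ is the fundamental class.
\end{lemma}

\begin{proof}
We must show that the transgression of the fundamental class vanishes. This is the primary obstruction $d\in H^{2n-3}(Q(2)_G;\Z_p)$ to a section of~\eqref{universal}.

Model $Q$ by a Reedy fibrant simplicial operad with $Q(0)$ a point~\cite{FTW}, with a strict action of a simplicial group modelling $G$. Pass to the equivalent suboperad of those operations all of whose unary restrictions are the identity. Then $Q(1)$ is a point too.

Let $T=\prod_{\{i,j\}}Q(\{i,j\})$, the product over the two-element subsets of $\{1,2,3\}$. Restriction gives a $\Sigma_3$--equivariant map $Q(3)\to T$ with fiber $Y_3$. In the arity filtration, the third layer over $v\in Q(2)$ is the space of paths from $v\circ_1v$ to $v\circ_2v$ in the fiber over $(v,v,v)$. So $d$ is the primary difference of these two lifts of the diagonal $\Delta\colon Q(2)_G\to T_G$.

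The fundamental class of the map $Q(3)_G\to T_G$ generates
\[
H^{2n-2}(T_G,Q(3)_G;\Z_p)\cong H^{2n-2}(T,Q(3);\Z_p)\cong\Z_p .
\]
This group embeds in $H^{2n-2}(T;\Z_p)$, as the span of the Arnold relation
\[
\omega_{12}\omega_{23}+\omega_{23}\omega_{31}+\omega_{31}\omega_{12}.
\]
Since $n$ is even, the classes $\omega_{ij}=\omega_{ji}$ have odd degree. Hence $\Sigma_3$ acts on the fundamental class by the sign.

The antipodal map of $\rS^{n-1}$ has degree one, and $p$ is odd. So the map from $Q(2)$ to its strict quotient $\bar Q=Q(2)/\Sigma_2$ is a mod~$p$ homology isomorphism. We may therefore replace $T$ by $\bar T=\bar Q^3$, on which $\Sigma_3$ acts by permuting the factors. Represent the fundamental class by cochains
\[
a\in C^{2n-2}(\bar T_G;\Z_p),\qquad b\in C^{2n-3}(Q(3)_G;\Z_p),\qquad\delta a=0,\quad\delta b=a|_{Q(3)_G}.
\]
Since $6$ is invertible, we can average so that $\Sigma_3$ acts on both $a$ and $b$ by the sign. Then $a$ vanishes on every simplex that is fixed by a transposition.

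For $i=1,2$, let $b_i$ be the pullback of $b$ along
\[
\circ_i\colon(Q(2)\times Q(2))_G\longrightarrow Q(3)_G .
\]
The image of $\circ_i$ in $\bar T_G$ is fixed by the transposition $(i\ i{+}1)$. Hence $b_i$ is a cocycle. The map $\circ_i$ intertwines this transposition with the involution on the inner factor $Q(2)$, so that involution negates $b_i$. It also acts trivially on cohomology, because the map to $(Q(2)\times\bar Q)_G$ is a cohomology isomorphism. Therefore $[b_i]=0$. Up to sign, $d$ is the restriction of $[b_1]-[b_2]$ to the diagonal, and so $d=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Proposition~\ref{model}, it suffices to show that $\lambda_1\simeq\lambda_2$. As $V$ is $p$--complete, we may test this on the simply-connected $(2n-1)$--manifold $\rS(N_1)$. By Lemma~\ref{W}, the only obstruction is the primary difference
\[
o\in H^{2n-4}(\rS(N_1);\Z_p)\cong H^{n-3}(N_1;\Z_p)\cong H_3(N_1;\Z_p).
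\]
The isomorphisms come from the Gysin sequence and Poincar\'e duality. This settles the case $H_3(N_1;\Z_p)=0$.

Now let $n$ be even, and pull the class of Lemma~\ref{class} back to $V$. Under the isomorphisms $H^*(S;\Z_p)\cong H^*(\rS(N_i);\Z_p)$ we have $o=\pm(\lambda_1^*w-\lambda_2^*w)$. We show that both terms vanish.

The exponential map identifies the family of slices over $N_i$ with the completed configuration categories of the tangent spaces. It identifies $\lambda_i$ with the family of linear embeddings $\R\to T_xN_i$. Hence the map $\rS(N_i)\to\Map(E_1,Q)_G$ factors through the sphere bundle $B\mathrm{SO}(n-1)$ of the universal oriented $n$--plane bundle. Since $n-1$ is odd, the ring $H^*(B\mathrm{SO}(n-1);\Z_p)$ is generated by Pontryagin classes, and these come from $B\mathrm{SO}(n)$. So $\lambda_i^*w$ comes from $H^{2n-4}(N_i;\Z_p)$, which is zero because $2n-4>n$.
\end{proof}

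\section{Applications}\label{s6}

\begin{corollary}\label{groups}
For closed simply-connected smooth manifolds $N$ of dimension $n\geqslant5$, the isomorphism types of the groups
\[
\pi_k\Emb_*(\rS^1,N)\otimes\Z[1/2]\qquad\text{and}\qquad H_k(\Emb_*(\rS^1,N);\Z[1/2]),\qquad k\geqslant1,
\]
depend only on the homotopy type of $N$. The same holds for $\pi_k\Emb(\rS^1,N)\otimes\Z[1/6]$ if $n\geqslant7$, and for $H_k(\Emb(\rS^1,N);\Z[1/6])$ if $n\geqslant8$ is even.
\end{corollary}

\begin{proof}
The proof of Proposition~\ref{model} shows that both spaces of knots are nilpotent of finite type, with fundamental group $\pi_2N$. Their completions therefore determine the ranks and the $p$--primary torsion of their homotopy and homology groups. Apply Theorem~\ref{A}, Theorem~\ref{B}, and Proposition~\ref{loops}.
\end{proof}

\begin{example}
For each $m\geqslant4$, there are infinitely many closed smooth manifolds that are homotopy equivalent to $\mathbb{CP}^m$ and distinguished by their rational Pontryagin classes~\cite{Hs}. By Novikov's theorem they are pairwise non-homeomorphic. For every such manifold $N$ and every prime $p\geqslant5$, we have
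\[
\Emb(\rS^1,N)^\wedge_p\simeq\Emb(\rS^1,\mathbb{CP}^m)^\wedge_p .
\]
\end{example}

We have not decided whether the integral homotopy type of $\Emb(\rS^1,N)$ is a homotopy invariant of simply-connected closed manifolds. At the prime $2$ the proof of Lemma~\ref{kill} breaks down, since $K(\F_2,2)$ is not $\bL$--acyclic. At odd primes, Theorem~\ref{B} omits $p=3$, dimensions below $7$, and odd dimensions with $H_3(N;\Z_p)\neq0$. Theorem~\ref{C} holds in all these cases, so it would suffice to choose the equivalence of configuration categories compatibly with the linear sections.

\end{document}
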